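# Free groups of exotic diffeomorphisms of simply-connected 4–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using $U(k)$ monopoles with $k$ spinors, we define invariants of iterated commutators of diffeomorphisms of a 4–manifold, and compute them by a residue formula. As a consequence, for many closed simply-connected 4–manifolds the group of isotopy classes of homologically trivial diffeomorphisms contains a non-abelian free group.

## 1 Introduction

How far smooth isotopy differs from topological isotopy on a closed simply-connected 4–manifold $X$ is measured by the Torelli group $\mathcal T(X)$. This is the group of isotopy classes of diffeomorphisms acting trivially on homology; all its elements are topologically isotopic to the identity [Q, GGHKP]. Ruberman showed that it can be non-trivial [R1], and indeed infinitely generated [R2]. Baraglia [B] and Konno [Ko] extended infinite generation to the whole mapping class group. Non-trivial elements have since been found on irreducible manifolds [BK2] and on the 4–sphere [KPT].

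The Donaldson and Seiberg–Witten invariants of diffeomorphisms add under composition, so they see only the abelianization of $\mathcal T(X)$. In the non-abelian direction, Sadykov [Sa] has shown, conditionally on an announced skein-theoretic calculation for exotic 4–spheres, that every finite group embeds in the Torelli group of some homotopy sphere. Here we construct gauge-theoretic invariants which reach every term of the lower central series, and obtain the following.

**Theorem 1.** *Let $M$ be a closed simply-connected smooth 4–manifold with $b^+,b^-\ge3$, having a non-zero basic class whose Seiberg–Witten invariant is odd. Put $X=M\#(S^2\times S^2)$. Then the commutator subgroup of $\mathcal T(X)$ contains a free group of rank two. Every non-trivial element of this free group survives in some nilpotent quotient of $\mathcal T(X)$.*

By [T], $M$ may be any simply-connected symplectic manifold with $b^\pm\ge 3$ and $c_1\neq0$. Taking $M=E(n)\#\overline{\mathbf{CP}}^2$ gives the manifolds
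$$Z_n=\#_{2n}\mathbf{CP}^2\,\#_{10n+1}\overline{\mathbf{CP}}^2\qquad(n\ge2)$$
of [R2]. So $\mathcal T(Z_n)$ is not amenable and satisfies no group law. Moreover it contains a free group on which the Donaldson series of [R2], and every other additive invariant, vanishes. By contrast, Sullivan's work [Su] implies that the Torelli group of a closed simply-connected manifold of dimension at least 6 contains no non-abelian free group.

The method belongs to the monopole cobordism program of Pidstrigach–Tyurin and Feehan–Leness [PT, FL], and uses Taubes' large perturbation [T]; higher-rank monopoles were studied in [Z]. The closest precedent is [ST], where rank-two equations with two spinors are applied to the simple type conjecture. We use no result of that paper. Our moduli spaces are analogous to the Quot schemes of [OP], and our residue bracket to the wall-crossing bracket of [GJT]. We need no gluing theorem for bubbles, because unwanted moduli spaces are cancelled geometrically.

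## 2 Monopoles with several spinors

Throughout, $X$ is closed, oriented and simply-connected, with $b^+\ge4$ even. Homology of configuration spaces has rational coefficients. Fix a set $I$ of $N$ *labels*, and a spin$^c$ structure $\mathfrak s_i$ for each $i\in I$. A *family* over a compact manifold $B$ consists of:

1. A smooth bundle with fibers $X_b\cong X$, whose monodromy acts trivially on homology.
2. A fiberwise metric, and extensions of the $\mathfrak s_i$ to the vertical tangent bundle, with spinor bundles $S_i^\pm$ and fiberwise spin$^c$ connections.
3. A smoothly varying self-dual harmonic form $\omega_b$ of unit $L^2$ norm.

A *configuration* on $X_b$ with labels $J\subset I$ is a Hermitian bundle $E$, a unitary connection $A$, and sections $\Phi_i$ of $S_i^+\otimes E$ for $i\in J$. Its *type* is
$$\beta=(J,k,c,h),\qquad k=\operatorname{rk}E,\quad c=c_1(E),\quad h=\operatorname{ch}_2(E)[X].$$
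A type is *balanced* if $k=|J|$. A type with the same $J,k,c$ as $\beta$ and larger $h$ is *above* $\beta$.

Configurations with disjoint labels have a direct sum, and types add. Rank zero is allowed, so that a vanishing spinor splits off. A configuration is *irreducible* if it is not a non-trivial sum.

Clifford multiplication $\rho$ identifies $i\Lambda^+$ with the traceless Hermitian endomorphisms of each $S_i^+$. Put $\Omega=\rho(i\omega_b)\otimes1_E$ and $\mu(\Phi)=\sum_i(\Phi_i\Phi_i^*)_0$, where only the trace over $S_i^+$ is removed. The equations are
$$D_A\Phi_i=0,\qquad \rho(F_A^+)=\mu(\Phi)-r\Omega. \tag{1}$$
The map $\mu$ is not proper, so the usual bound on $\Phi$ is unavailable. The next lemma replaces it.

The number $\deg_b\beta=-\langle\rho(F_A^+),\Omega\rangle_{L^2}$ is a constant multiple of $c\cdot[\omega_b]$. For a constant $C>0$, set
$$\mathcal E_b(\beta)=r\deg_b\beta-16\pi^2h+Crk,\qquad w_b(\beta)=\mathcal E_b(\beta)+r^{8/5}k,\qquad W=(N+1)r^{8/5}.$$
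**We consider only solutions with $\|\Phi_i\|_{L^2}^2\le W$ for all $i$.** A configuration is *interior* if these inequalities are strict. Fix a Euclidean norm on $H^2(X;\mathbf R)$ so small that $|c|^2/k\le2\|F_A\|^2$ for every connection on every fiber.

**Lemma 2.1.** *There is a constant $C$, depending on the family, with the following property for all large $r$. If a solution of (1) has $k\ge1$, $|J|\le k\le N$ and $w_b(\beta)\le W+1$, then all its summands are balanced, and*
$$|c|^2/k+\|\Phi\|^2<\mathcal E_b(\beta).$$
*In particular it is interior.*

*Proof.* Chern–Weil theory gives $\|\rho(F_A^+)\|^2=2\|F_A\|^2+16\pi^2h$. The Weitzenböck formula and (1) therefore give
$$\|\nabla_A\Phi\|^2+2\|F_A\|^2\le r\deg_b\beta-16\pi^2h+C_0\|\Phi\|^2. \tag{2}$$
By hypothesis the right side is $O(r^{8/5})$, so $\|F_A\|=o(r)$.

Let $\pm\lambda$ be the eigenvalues of $\Omega$. By unique continuation, $\lambda>0$ almost everywhere. Hence $\lambda>0$ and $|\rho(F_A^+)|\le r\lambda/2$ outside a set whose volume $\varepsilon$ tends to zero as $r\to\infty$. This is uniform in $b$, because $B$ is compact.

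At a point where these inequalities hold, split $\Phi$ into two $k\times|J|$ matrices $P,Q$ along the eigenspaces of $\Omega$. The curvature equation gives
$$r\lambda\le PP^*-QQ^*\le3r\lambda,\qquad |PQ^*|\le r\lambda/2 .$$
Thus $|J|\ge k$. The same holds for each summand, so all summands are balanced. Now $P$ is invertible, and the second inequality bounds $Q$. It follows that $|\Phi|^2\le C_1r$ at such points. By the Hölder, Kato and Sobolev inequalities,
$$\|\Phi\|^2\le C_2r+C_2\varepsilon^{1/2}\big(\|\nabla_A\Phi\|^2+\|\Phi\|^2\big).$$
For large $r$ this gives $(C_0+1)\|\Phi\|^2<Cr+\|\nabla_A\Phi\|^2$, with $C$ independent of $r$. Substitute in (2). ∎

### 2.1 Perturbations

We need large perturbations which respect both direct sums and bubbling. Let $G=(1+\nabla_A^*\nabla_A)^{-2}$ act on sections of $E$. A *test section* with label $i$ is an expression
$$\psi=f_0Gf_1G\cdots f_nG\langle\Phi_i,\phi\rangle,$$
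where the $f_a$ are smooth functions and $\phi$ is a smooth section of $S_i^+$. Kato's inequality gives $\|\psi\|_{L^\infty}\le\mathrm{const}\,\|\Phi_i\|_{L^2}$, independently of $A$.

We also let each label $i$ carry an auxiliary variable $u_i$ in a Euclidean space $U_i$. The *observables* are the integrals $\int\langle\psi,\psi'\rangle$, the coordinates of the $u_i$, and the smooth functions of $b$. They are gauge invariant.

**Lemma 2.2.** (a) *Let $E_J$ be the smallest parallel subbundle of $E$ carrying the spinors with labels in a subset $J$. The observables with labels in $J$ determine $E_J$, with its connection and spinors, up to isomorphism. If all observables pairing $J$ with the other labels vanish, this configuration is a summand.*

(b) *A compact manifold of gauge classes of smooth irreducible configurations of balanced type is embedded by finitely many observables. Finitely many test sections span every fiber of $E$ along it.*

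*Proof.* Write $\Delta=\nabla_A^*\nabla_A$. Suppose a bounded operator between $L^2$ spaces intertwines $G$ and multiplication by functions. Then it is a bundle map, and it is smooth because it preserves $\bigcap_n\operatorname{dom}\Delta^n$. It also intertwines $[\Delta,f]=\Delta f-2\nabla_{\operatorname{grad}f}$, so it is parallel.

Apply this to the projection onto the closed span of the test sections with labels in $J$. We find that this span is $L^2(E_J)$. Equality of observables produces an intertwining isometry between two such spans, and vanishing of the mixed observables makes two spans orthogonal. This proves (a).

For an irreducible configuration, the test sections span a dense subspace of $L^2$. Applying $G$, they span a dense subspace of $C^0$, so they span each fiber. Suppose a tangent vector annihilates all observables. Then $\langle\dot\psi,\psi'\rangle+\langle\psi,\dot\psi'\rangle=0$ pointwise, so $\dot\psi=\zeta\psi$ for a single skew-Hermitian endomorphism $\zeta$. After an infinitesimal gauge transformation, every $\dot\psi$ vanishes. Then $\dot G=0$, whence $\dot\Delta=0$ and $\dot A=0$, and finally $\dot\Phi=0$. Part (b) now follows from (a) and compactness. ∎

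A *term* is an expression $\xi\otimes\psi$ in a Dirac equation, the Hermitian part of $\xi\otimes\psi\psi'^*$ in the curvature equation, or a vector $\xi\in U_i$. In each case the coefficient $\xi$ is smooth and bounded, and may depend on finitely many observables. The torus $T^J$ acts on configurations by $\Phi_i\mapsto t_i^{-1}\Phi_i$.

**Definition 2.3.** A *system* $\mathcal F$ consists, for each $J$, of the equations (1) and auxiliary equations $q_i(u_i)=0$, perturbed by a $T^J$–equivariant finite sum of terms. Here $q_i\colon U_i\to U_i$ is a product of identity maps of $\mathbf R$ and maps $z\mapsto z^n-1$ of $\mathbf C$. We require
$$\mathcal F(x\oplus x')=\mathcal F(x)\oplus\mathcal F(x').$$
Adding factors to the $q_i$ is called *stabilization*.

On the usual Sobolev completions, terms are smooth and have compact derivative. So the equations remain Fredholm modulo gauge.

Let $\Sigma$ be a compact invariant manifold of irreducibles with labels $J$. By Lemma 2.2(b) and averaging, any smooth equivariant perturbation along $\Sigma$ is realized by a sum of terms. If the coefficients are supported near the image of $\Sigma$, this sum vanishes on every direct sum that separates the labels of $J$. We may then use the same formula for all label sets containing $J$, and zero for the others, and we again have a system.

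**Lemma 2.4.** *Consider solutions of the differential equations of a system, with fixed labels and rank, with the $u_i$ bounded, and with $h$ bounded below. A subsequence, of constant type $\beta$, converges away from finitely many points to a smooth solution of type $\beta$ or of a type above $\beta$. All observables and the norms $\|\Phi_i\|$ converge. If the limit has type $\beta$, the convergence is smooth everywhere.*

*Proof.* The terms are bounded in $L^\infty$. Pair the Weitzenböck formula with $|\Phi|^{2p}\Phi$, integrate by parts once on both sides, and discard $|\mu|^2\ge0$. This gives
$$\int|\Phi|^{2p}|\nabla_A\Phi|^2\le \mathrm{const}\,(p+1)^2\int(1+|\Phi|)^{2p+2}.$$
Moser iteration bounds $\Phi$, and hence $F_A^+$, in $L^\infty$. The bound on $h$ then bounds $\|F_A\|_{L^2}$.

Uhlenbeck's theorems [U1, U2] apply to connections with $F^+$ bounded in $L^\infty$ and $F$ bounded in $L^2$, as in [Kr, §3]. They give a subsequence converging modulo gauge, weakly in $W^{1,p}_{loc}$ off a finite set, to a connection which extends to a $W^{1,p}$ connection on a bundle over $X$. The spinors converge to bounded sections of finite energy.

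Suppose $s_n\to s$ boundedly and almost everywhere. Then $(1+\Delta_{A_n})^{-1}s_n$ is bounded in $L^\infty$ and in energy. Points have zero capacity, so its only possible limit is $(1+\Delta_A)^{-1}s$. Thus test sections converge in every $L^p$ with $p<\infty$. The observables therefore converge, and the limit solves the equations. It is smooth by elliptic regularity.

Finally, $F^+$ converges in $L^2$, while $\|F^-\|$ is lower semicontinuous. So $h$ cannot decrease. If it is unchanged, no curvature concentrates, and bootstrapping gives smooth convergence. ∎

From now on, *closed*, *compact* and *near* refer to this convergence.

### 2.2 Homology classes

For balanced $\beta$, let $\mathcal B_\beta$ be the space of interior irreducible configurations modulo $(\mathcal G_E\times T^J)/U(1)$. This group acts freely, and the reducibles have infinite codimension, so $\mathcal B_\beta\simeq B\mathcal G_E\times BT^{k-1}$.

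Let $m_i$ be the standard generators of $H^2(BT^J)$, let $\mathbb E$ be the universal bundle, and fix $j\in J$. As in [AB, §2], $H^*(\mathcal B_\beta)$ is generated by the classes $m_i-m_j$ and the Künneth components of $\operatorname{ch}(\mathbb E)e^{-m_j}$. It is concentrated in even degrees, and monodromy acts trivially on it.

The determinant line is orientable [D], and monodromy preserves its orientation. Indeed, the sign is multiplicative under sums and trivial for line bundles, and line bundles generate $K^0(X)$.

The expected dimension on one fiber is
$$d(\beta)=2c^2-4kh-k^2(1+b^+)-(k-1)+2\sum_{i\in J}\operatorname{ind}_{\mathbf C}(D_A\text{ on }S_i^+\otimes E).$$
Two features will be important. **The number $d(\beta)$ is odd, and it drops by $2k$ when $h$ rises by one.**

Say that $\beta$ is *regular* over $Y\subset B$ if its solutions over $Y$ are interior and irreducible, and no type above $\beta$ has solutions over $Y$. Its moduli space is then compact. Over a loop in $Y$, or a path with no solutions at its ends, it carries a class in $H_{d(\beta)+1}(\mathcal B_\beta)$. We divide this class by $\prod_{i\in J}\deg q_i$, so that it is unchanged by stabilization. If there are no solutions over $Y_0\subset Y$, the usual cobordism argument gives a class
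$$\nu_\beta\in H^1\big(Y,Y_0;H_{d(\beta)+1}(\mathcal B_\beta)\big).$$

Lastly, let $Z$ be a compact moduli space with boundary, of type $\beta+\beta'$, where $\beta'$ has rank one and label $i$. Assume that it has no bubbling, and that its reducibles lie off the boundary and are sums of irreducibles of types $\beta$ and $\beta'$. They form the fixed set $Z^{red}$ of the circle with parameter $z=m_i-m_j$. Let $\mathcal N$ be the index bundle of the off-diagonal part of the linearization, with the complex structure of weight one. Localization on a manifold with boundary [Ka], applied to a finite-dimensional reduction, gives
$$\langle\theta,[\partial Z]\rangle=\pm\operatorname{Res}_z\big\langle\theta/e(\mathcal N),[Z^{red}]\big\rangle\qquad\text{for }\theta\in H^*(\mathcal B_{\beta+\beta'}). \tag{3}$$
Here we expand in descending powers of $z$ and take the coefficient of $z^{-1}$. Replacing $[Z^{red}]$ on the right by a product class $a\times a'$ defines a class $[a,a']\in H_*(\mathcal B_{\beta+\beta'})$.

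## 3 Some basic theorems for 2–parameter families

Our first result says that over a 2–complex, $\nu_\beta$ is the only obstruction to removing a moduli space. Its second half controls the effect of the removal on other types.

**Theorem 3.1.** *Let $Y_0\subset Y$ be subcomplexes, of dimension at most 2, of a smooth triangulation of $B$. Suppose that $\beta$ is regular over $Y$, that it has no solutions over $Y_0$, and that $\nu_\beta=0$. After stabilization there is a homotopy of systems, constant near $Y_0$, to a system with no solutions of type $\beta$ over $Y$.*

*Let $\mathcal C$ be a closed set of configurations, with bounded rank and with $h$ bounded below, which contains no solution. Suppose that*

$(*)$ *whenever $x\oplus x'\in\mathcal C$, with $x$ interior and irreducible of type $\beta$ over $Y-Y_0$, we have $x'\in\mathcal C$.*

*Then the homotopy can be chosen to have no solutions in $\mathcal C$.*

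The empty configuration counts as a solution, so $(*)$ includes the condition $x\notin\mathcal C$.

*Proof.* Add to $\mathcal C$ the configurations over $Y$ which would violate regularity. This preserves $(*)$.

Choose a rooted spanning forest in $Y$. Its roots are to be the vertices of $Y_0$, together with one vertex in each component of $Y$ that misses $Y_0$. We clear the simplices not in $Y_0$ one at a time: first the roots, then the forest edges moving outward, then the other edges, then the 2–simplices. Each change is supported away from the simplices already cleared.

After a small perturbation, the solutions over the current simplex $\Delta$ form a compact manifold $Z\subset\Delta\times\mathcal B_\beta$. Its tangent bundle is stably the index bundle, so it defines a normal bordism class [Kos]. For a forest edge this class is taken relative to the free end, and so is zero. In the other cases the bordism group is rationally $H_*(\mathcal B_\beta)$. For a vertex or a 2–simplex, $Z$ is odd-dimensional. For a remaining edge, $[Z]$ is a value of $\nu_\beta$. So the class always has finite order $n$.

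Stabilizing by $z^n-1$ replaces $Z$ by $n$ copies of itself. We may therefore assume that $Z$ has a normal null-bordism $\Sigma$ lying over the uncleared part of $\Delta$. We take $\Sigma$ to be embedded and to consist of smooth configurations.

Write $\mathcal F|_\Sigma=t\sigma_0$, where $t$ is a defining function for $Z$ in $\Sigma$. Extend $\sigma_0$ to a sum of terms. Stabilize one label of $J$ by variables $v=(v_0,\dots,v_p)$, with equation $v=0$, and replace $\mathcal F$ by $\mathcal F-\sum v_a\sigma_a$, cut off for large $v$. This changes no solutions of any type. The new expression vanishes on the lift
$$\Sigma'=\{v=(t,0,\dots,0)\}$$
of $\Sigma$. Choose $\sigma_1,\dots,\sigma_p$ so that its fiberwise linearization is onto along $\Sigma'$. Its zero set of type $\beta$ over $\Delta$ is then, near $\Sigma'$, a manifold $V$.

The map $v\colon V\to\mathbf R^{p+1}$ has zero set $Z$, and $\Sigma'$ is a stably framed null-bordism of $Z$ in $V$. Take $p$ large. The Pontryagin–Thom theorem then gives a nowhere-zero map $v'$ which equals $v$ outside any prescribed neighborhood of $\Sigma'$. After rescaling, $v'$ is bounded independently of that neighborhood.

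By Lemma 2.2(b), $v'-v$ extends to a bounded invariant function $\chi$ of the observables with labels in $J$, supported near the image of $\Sigma'$. For each label set $J'\supset J$, replace the equation $v=0$ by
$$v+s\,\chi\prod_{l\in J'-J}\chi_l=0,\qquad 0\le s\le1.$$
Here $\chi_l$ is an invariant bump function of finitely many observables pairing $J$ with $l$, equal to one where they vanish. This is a homotopy of systems. By Lemma 2.4, if the support of $\chi$ is small, any solution of type $\beta$ over $\Delta$ in that support lies in $V$. So at $s=1$ there are none.

It remains to avoid $\mathcal C$. Shrink the supports of $\chi$ and the $\chi_l$, using more and more observables from a countable dense set. If solutions in $\mathcal C$ persisted, they would lie in these supports, and Lemma 2.4 would give a limit in $\mathcal C$. By Lemma 2.2(a), the limit is $x\oplus x'$ with $x\in\Sigma'$. Only the equation for $v$ has been altered, so $x'$ solves the old system. But $x'\in\mathcal C$ by $(*)$, a contradiction. ∎

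Next we show that the classes $\nu_\beta$ are invariant even under cobordisms along which bubbling occurs.

**Theorem 3.2.** *Let $B$ be a compact connected oriented surface with boundary. Suppose that all solutions of type $\beta$, and of the types above it, are interior and irreducible over $B$. If $\beta$ is regular over $\partial B$, then $\nu_\beta(\partial B)=0$.*

*Proof.* We prove a more general statement by induction on the degree of $a=\nu_\beta(\partial B)$. We allow any label set, and extra equations given by equivariant functions of the observables, with values in an oriented representation of $T^J/U(1)$. We also replace the solution set by any compact, invariant, relatively open subset $Z$ consisting of irreducibles. The degree of $a$ is still assumed even.

Suppose $a$ has degree zero. Types above $\beta$ exist only if $k\ge2$, and then they have expected dimension at most $-3$ over $B$. The highest one that occurs is compact, so a small perturbation removes it. Continuing downward, we reach a compact oriented 1–manifold of type $\beta$. Hence $a=0$.

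Suppose $a$ has positive degree. It suffices to show that the ideal $\mathfrak a=\{\theta:a\cap\theta=0\}$ contains all the generators of $H^*(\mathcal B_\beta)$. Adding the equation $0=0$, in the representation of weight $m_i-m_j$, replaces $a$ by $a\cap(m_i-m_j)$. So $m_i-m_j\in\mathfrak a$ by induction.

To reach the other generators, introduce a new label $*$ with a spin$^c$ structure $\mathfrak s_*$. Choose irreducible configurations $x_b'$ with this label on the trivial line bundle, varying smoothly with $b$. Add a term making them solutions, and real variables making the fiberwise linearization onto. The kernel bundle is orientable, hence trivial over $B$. So by adding real equations we can make $x_b'$ an isolated non-degenerate solution on each fiber.

Now consider (1) in rank $k+1$, with labels $J\cup\{*\}$ and with the terms and extra equations of both problems. The set $Z\oplus x'$ consists of solutions. No other solutions near it are reducible, because the summands of a convergent sequence converge to summands of the limit. Likewise no higher types occur near it over $\partial B$.

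By Lemma 2.2(a) and the Stone–Weierstrass theorem, there is an invariant function $\varrho$ of the observables which is negative on $Z\oplus x'$ and positive on the frontier of a small compact neighborhood. The equation $\varrho=0$ cuts out a new problem of the allowed kind.

Let $n$ be the virtual rank of the off-diagonal index $\mathcal N$, and assume that $n\ge0$. For $l\ge1$, add $n-1+l$ equations $0=0$ of weight $z$. The resulting boundary class has degree $\deg a-2l$, so it vanishes by induction. Every $\theta\in H^*(\mathcal B_\beta)$ is the restriction of a class in rank $k+1$, since $\operatorname{ch}$ is additive. Formula (3) therefore gives $\langle\theta\,s_l(\mathcal N),a\rangle=0$, where $s_l$ is the Segre class. Hence $\operatorname{ch}_l\mathcal N\in\mathfrak a$ for every $l\ge1$.

Up to conjugation, and summands involving only the $m_i$, the bundle $\mathcal N$ is the index of the Dirac operator of $\mathfrak s_*$ plus that of $d^*+d^+$, both coupled to $\mathbb E$. By the index theorem for families, $\mathfrak a$ contains the positive-degree components of
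$$\big(\operatorname{ch}(\mathbb E)e^{-m_j}\zeta\big)/[X],\qquad \zeta=e^{c_1(\mathfrak s_*)/2}\hat A(X)+\zeta_0,$$
where $\zeta_0$ is a fixed class with constant term $-2$. Since $b^+>0$, the classes $c_1(\mathfrak s_*)$ for which $n\ge0$ are Zariski dense. The differences of the corresponding $\zeta$ span $H^2(X)\oplus H^4(X)$, and each $\zeta$ has constant term $-1$. So the $\zeta$ span $H^*(X)$, and $\mathfrak a$ contains every generator. ∎

Finally we reduce to finitely many types. Choose generic numbers $\eta_\beta\in(0,1)$; they serve only to put certain hypersurfaces in general position.

- A configuration with $k\ge1$ and $|J|\le k\le N$ is *active* if $w_b(\beta)\le W+\eta_\beta$.
- A system is *tame* if every active solution is interior, has only balanced summands, and has $w_b>2$.
- Put $\delta(\beta)=2Crk-16\pi^2h$. A balanced type is *small* if $|c|^2/k\le\delta(\beta)$, and *large* otherwise.
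- A tame system is *good* if no active solution has large type.

The equations (1) are tame by Lemma 2.1. For any system, the $L^\infty$ bound on $F^+$ bounds $\deg_b$, so $h$ is bounded below on active solutions. For a tame system, summands and limits of active solutions are active. Sums of small types are small, because $|c|^2/k$ is subadditive, and types above large types are large.

If $w_b(\beta)>2$ on $Y-Y_0$, the configurations violating tameness satisfy $(*)$. If in addition $\beta$ is small, so do those violating goodness.

**Theorem 3.3.** *Let $B$ be closed, and let $\hat B$ be the bundle of unit self-dual harmonic forms over $B$, carrying its tautological family. For large $r$, after stabilization, the equations (1) over $\hat B$ are homotopic through tame systems to a system which is good near the 2–skeleton of some triangulation.*

*Proof.* We shall maintain, for all active solutions, the inequality
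$$|c|^2/k<\mathcal E_b(\beta)+k^2+\eta_\beta. \tag{4}$$
It holds initially by Lemma 2.1, and it implies $w_b>2$. It passes from two types to their sum, so the active configurations violating it can be included in $\mathcal C$, provided we cancel only where (4) holds. Only finitely many types are ever active and satisfy (4) at the same point.

For each such large type $\beta$, let $Y_\beta\subset\hat B$ be the set where it is active, and let $Y_\beta^0\subset Y_\beta$ be the set where (4) fails. Both are sublevel sets of $\deg\beta$. Since the $\eta_\beta$ are generic, we can triangulate $\hat B$ so that all these sets are subcomplexes.

Because $\beta$ is large, $Y_\beta^0$ contains a neighborhood of $\{\deg\beta\le0\}$. On a fiber of $\hat B$, write $\deg\beta=\langle c^+,\omega\rangle$. The points at which $\omega$ is a positive multiple of $c^+$ have codimension $b^+-1\ge3$. Away from them, the deformation
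$$\omega\mapsto\frac{\omega-tc^+}{|\omega-tc^+|},\qquad t\ge0,$$
decreases the degree and eventually enters $Y_\beta^0$. Hence $H_1(Y_\beta,Y_\beta^0)=0$.

Treat these types in order of increasing rank, and within each rank in order of decreasing $h$. When we reach $\beta$, it is regular over the 2–skeleton of $Y_\beta$. Indeed, a reducible solution would have a large active summand, and the types above $\beta$ are large and active; all of these have already been removed. Theorem 3.1 now removes $\beta$, while preserving tameness, (4), and the earlier removals. At the end, compactness extends goodness to a neighborhood of the 2–skeleton. ∎

## 4 Invariants of commutators

Call a type *relevant* if it is small and $\delta\le3CrN$. There are finitely many relevant types. They satisfy $w_b=r^{8/5}k+O(r^{3/2})$, so for large $r$ they are active, with $w_b>2$, at every point. For a good system, summands and limits of relevant solutions are again relevant.

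In this section we cancel only relevant types, always in order of increasing rank and then decreasing $h$. We use the second half of Theorem 3.1 to preserve goodness and all earlier cancellations.

Let $B_0$ be a regular neighborhood of the 2–skeleton in Theorem 3.3, over which the system is good. Then $\pi_1B_0=\pi_1B$. Remove all relevant solutions over a base point of $B_0$.

Consider based loops in $B_0$, equipped with good systems which agree near their ends with the system at the base point. Up to stabilization and homotopy, these form a group $\Gamma$ under concatenation. Pulling back our system gives a homomorphism $\pi_1B\to\Gamma$.

Fix line bundles $L_i$ for $i\in I$, chosen before $r$, and identify them with their Chern classes. Let $\alpha_J$ be the type of $\bigoplus_{i\in J}L_i$ with labels $J$. These types are relevant for large $r$. A relevant type $\beta\neq\alpha_J$ with labels $J$ is *excessive* if $h(\beta)\ge h(\alpha_J)$.

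**Definition 4.1.** Let $\Gamma_k$ consist of the classes having a representative with no relevant solutions of rank less than $k$. Let $\Gamma_k^0$ consist of those having such a representative which also has no excessive solutions of rank $k$. For $|J|=k$, define
$$\nu_J\colon\Gamma_k^0\to H_*(\mathcal B_{\alpha_J})$$
by evaluating $\nu_{\alpha_J}$ on a representative of the latter kind.

To see that $\nu_J$ is well defined, take a homotopy between two such representatives. Since $H^1(D^2,\partial D^2)=0$, Theorem 3.1 removes from it all relevant types of rank less than $k$, and then the excessive types of rank $k$. The type $\alpha_J$ is now regular over the homotopy, so the two values agree. Clearly $\nu_J$ is a homomorphism, and it vanishes on $\Gamma_{k+1}$.

**Theorem 4.2.** (a) *For $k\le N$ we have $[\Gamma_k,\Gamma]\subset\Gamma_{k+1}$.*

(b) *If $k<N$, $x\in\Gamma_k^0$ and $y\in\Gamma_1^0$, then $[x,y]\in\Gamma_{k+1}^0$. For $|J|=k+1$,*
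$$\nu_J([x,y])=\sum_{i\in J}\pm\big[\nu_{J-i}(x),\nu_i(y)\big].$$

*Proof.* Let $S$ be a torus with a disc removed, with standard generating loops $\gamma_x,\gamma_y$ based at $p\in\partial S$. Put representatives of $x$ and $y$ on these loops, and pull them back to $S$ by a retraction. The boundary then represents $[x,y]$.

For each label set $J$, choose annuli $R_J$ parallel to $\gamma_x$ and $R_J'$ parallel to $\gamma_y$. They are to miss $\partial S$, to miss the loops they are parallel to, and to be disjoint from the other annuli in the same direction.

Call a relevant type *absent* if it has rank less than $k$ or, in case (b), if it is excessive of rank $k$. Absent types have no solutions over $\gamma_x$, and we keep it so. We claim that the solutions of each absent type with labels $J$ can be confined to the interior of $R_J$. We claim also that those of each other relevant type of rank $k$ can be confined to the interior of $R_J\cup R_J'$.

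Suppose this has been done for the types preceding $\beta$. Neither $\beta$ nor any type above it has reducible solutions, since the summands would lie over disjoint annuli. The type $\beta$ is regular over the region to be cleared, and Theorem 3.2 gives $\nu_\beta(\partial S)=0$. Now $\partial S$ generates both
$$H_1(S-R_J,\gamma_x)\qquad\text{and}\qquad H_1\big(S-(R_J\cup R_J'),p\big).$$
So Theorem 3.1 applies, which proves the claim. In particular no relevant solutions of rank at most $k$ remain over $\partial S$. This proves (a).

In case (b), the excessive types of rank one have no solutions anywhere on $S$, and we keep this true as well. Let $|J|=k+1$. A reducible relevant solution with labels $J$ must have exactly two summands, with labels $J-i$ and $i$, and it must lie over the square
$$\square_i=R_{J-i}'\cap R_i.$$
Neither summand is excessive, because $\square_i$ misses $R_{J-i}$. So if the solution has $h\ge h(\alpha_J)$, its summands have types $\alpha_{J-i}$ and $\alpha_i$.

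Excessive types with labels $J$ therefore have no reducible solutions. Theorems 3.2 and 3.1 remove them successively over $\partial S$ and over the squares $\square_i$. This shows that $[x,y]\in\Gamma_{k+1}^0$.

Next apply Theorem 3.2 to $\alpha_J$ over the complement of the squares. It shows that $\nu_J([x,y])$ is the sum of the classes over the $\partial\square_i$. There is no bubbling over $\square_i$, so each of these classes is computed by (3).

It remains to identify the reducibles. Over $\square_i$, the solutions of type $\alpha_{J-i}$ avoid two opposite sides, and those of type $\alpha_i$ avoid the other two. Their fiber product thus carries the cross product of their classes on two arcs crossing the square. The first arc lies on the core of $R_i$, which meets no other solutions of type $\alpha_{J-i}$. That type is regular over $S-R_{J-i}$, where the core is homologous to $\gamma_x$ modulo $\partial S$. So the first class is $\nu_{J-i}(x)$. In the same way, the second is $\nu_i(y)$. ∎

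We now make this formula numerical. Put $K_i=c_1(\mathfrak s_i)+2L_i$, and suppose that $d(\alpha_i)=2j_i-1$ with $j_i\ge0$. We have $\mathcal B_{\alpha_i}\simeq\mathbf{CP}^\infty$; call its standard generator $\upsilon_i$, and put $\mathrm{sw}_i(x)=\langle\upsilon_i^{j_i},\nu_i(x)\rangle$. Order $I$ and define
$$\Pi=\prod_{i<l}(m_l-m_i)^{a_{il}},\qquad a_{il}=1+\tfrac12(L_i-L_l)\cdot(K_i-K_l).$$
For an enumeration $\sigma$ of $I$, let $\operatorname{Res}_\sigma$ denote the following operation: set $m_{\sigma(1)}=0$, and integrate each other variable against $dm/2\pi i$ over a circle, with $|m_{\sigma(2)}|<\dots<|m_{\sigma(N)}|$. Iterated commutators are left-normed.

**Corollary 4.3.** *For each polynomial $P$ in the differences $m_i-m_l$ there is a class $\theta_P\in H^*(\mathcal B_{\alpha_I})$ such that, for all $x_1,\dots,x_N\in\Gamma_1^0$,*
$$\big\langle\theta_P,\nu_I([x_1,\dots,x_N])\big\rangle=\sum_\sigma\ \prod_{p=1}^N\mathrm{sw}_{\sigma(p)}(x_p)\ \operatorname{Res}_\sigma(P\,\Pi). \tag{5}$$

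*Proof.* Iterating Theorem 4.2 gives one iterated residue for each $\sigma$. It is evaluated where $E$ splits completely, and there the bundles $\mathcal N$ split into pieces $\mathcal N_{il}$.

Write $L=L_i-L_l$. The operator $d^*+d^+$ coupled to $L$ has complex index $-L^2-1-b^+$. The two off-diagonal Dirac operators have determinant classes $K_i-2L$ and $K_l+2L$. Adding the three indices, we find that $\mathcal N_{il}$ has rank
$$n_{il}=j_i+j_l-a_{il}.$$

Let $\tau_i$ be the top Chern class of $\mathbb E|_{\mathrm{pt}}$ twisted by the line bundle with class $-m_i$. On the split locus,
$$\tau_i=\upsilon_i\prod_{l\neq i}(m_l-m_i+\upsilon_l).$$
Take $\theta_P=\pm P\prod_i\tau_i^{j_i}$. The factor $\prod_i\upsilon_i^{j_i}$ already has the degree of $\prod_i\nu_i$, so we may set $\upsilon_i=0$ in all the other factors. This gives each summand of (5), up to sign.

To compare the signs, note that an enumeration $\sigma$ orients the problem at a split configuration, as follows:

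- take the rank-one operators, each with the fixed homology orientation, in the order $\sigma$;
- orient the Lie algebra of $T^I/U(1)$ by the labels $\sigma(2),\dots,\sigma(N)$;
- give each $\mathcal N_{il}$ the complex structure in which the later label has weight one.

Use the initial segments of $\sigma$ to orient the intermediate problems. All the squares $\square_i$ are oriented alike, and the dimensions involved have parities independent of $\sigma$. So in these orientations the sign at each step depends only on the rank.

Now transpose two adjacent labels $i,l$. This exchanges two operators of odd index and reverses the orientation of the torus, and these two signs cancel. It also conjugates $\mathcal N_{il}$, contributing $(-1)^{n_{il}}$. That sign cancels the change from $(m_l-m_i)^{-n_{il}}$ to $(m_i-m_l)^{-n_{il}}$. So all the summands have a common sign, which we absorb in $\theta_P$. ∎

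## 5 Application to the structure of the Torelli group

Let $f\in\mathcal T(X)$, and let $K$ be a characteristic class whose Seiberg–Witten moduli space has expected dimension $2j-1\ge-1$. Evaluating $\upsilon^j$ on the moduli space of the mapping torus gives the 1–parameter invariant $\mathrm{SW}(f,K)\in\mathbf Z$ of [R3, BK1]. For all other $K$ we set $\mathrm{SW}(f,K)=0$. This invariant is additive in $f$, is natural up to sign under conjugation, and vanishes for all but finitely many $K$.

In rank one, (1) is the Seiberg–Witten equation, and its solutions satisfy $|\Phi|^2=O(r)$. So for relevant types of rank one, the class $\nu_\beta$ on a loop is given by the invariant $\mathrm{SW}$ of its monodromy. Homotopies of tame systems do not change it.

**Theorem 5.1.** *Let $X$ be closed and simply-connected, with $b^+\ge4$ even and $b^-\ge4$. Suppose that diffeomorphisms realize a finite-index subgroup of the automorphisms of the intersection form. Suppose also that $\mathrm{SW}(f,K)\neq0$ for some $f\in\mathcal T(X)$ and some $K\neq0$. Then the conclusions of Theorem 1 hold for $X$.*

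We first move the basic classes of $f$ far apart.

**Lemma 5.2.** *There are conjugates $f_0,\dots,f_4$ of $f$, spin$^c$ structures $\mathfrak t_\kappa$, and line bundles $L_\kappa$ such that, with $K_\kappa=c_1(\mathfrak t_\kappa)+2L_\kappa$:*

(a) *if $L^2\ge L_\kappa^2$, then $\mathrm{SW}(f_\lambda,c_1(\mathfrak t_\kappa)+2L)\neq0$ exactly when $\lambda=\kappa$ and $L=L_\kappa$;*

(b) *$(L_\kappa-L_\lambda)\cdot(K_\kappa-K_\lambda)\le-6$ for $\kappa\neq\lambda$.*

*Proof.* The rational intersection form has a summand $\langle1\rangle\oplus4\langle-1\rangle$ which is not orthogonal to $K$. In one half of its null cone, choose linearly independent integral vectors $e_0,\dots,e_4$ with $K\cdot e_\kappa\neq0$. Their pairwise products are positive.

Choose integral vectors $v_\kappa\perp e_\kappa$ of even square so that the functional $\ell_\kappa(x)=-\frac12v_\kappa^2\,(x\cdot e_\kappa)$ is positive on $K$. The powers of the corresponding Eichler transvection are
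$$\phi_\kappa^q(x)=x+q\big((x\cdot e_\kappa)v_\kappa-(x\cdot v_\kappa)e_\kappa\big)+q^2\ell_\kappa(x)e_\kappa .$$
For arbitrarily large $q$, all five are realized by diffeomorphisms. Let $\mathcal K$ be the finite support of $\mathrm{SW}(f,\cdot)$, and take conjugates $f_\kappa$ of $f$ with supports $\phi_\kappa^q\mathcal K$.

Choose $t_\kappa=c_1(\mathfrak t_\kappa)$ so that $-t_\kappa\cdot e_\kappa$ is much larger than all the other $|t_\kappa\cdot e_\lambda|$. Arrange also that the numbers $(x-t_\kappa)^2$, for $x\in\mathcal K$, are distinct. We have
$$(\phi_\lambda^qx-t_\kappa)^2=-2q^2\ell_\lambda(x)\,e_\lambda\cdot t_\kappa+O(q).$$
For $\lambda=\kappa$ these are distinct polynomials in $q$. So for large $q$ the maximum over all $(\lambda,x)$ is attained at a single fixed pair $(\kappa,x_\kappa)$, and $\ell_\kappa(x_\kappa)>0$. Put $K_\kappa=\phi_\kappa^qx_\kappa$. This gives (a). The product in (b) is
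$$-q^4\,\ell_\kappa(x_\kappa)\,\ell_\lambda(x_\lambda)\,e_\kappa\cdot e_\lambda+O(q^3),$$
which tends to $-\infty$. ∎

*Proof of Theorem 5.1.* Put $g_1=[f_1,f_2]$ and $g_2=[f_3,f_4]$. Let $\varphi$ be a non-trivial element of the free group on two letters. By Magnus' theorem [MKS], $\varphi$ lies in $\gamma_n-\gamma_{n+1}$ for some $n$, where $\gamma_*$ denotes the lower central series. Its leading term is a non-zero Lie element, which we write in the tensor algebra as $\sum_{\mathbf a}\varphi_{\mathbf a}\mathbf a$, summed over words $\mathbf a\in\{1,2\}^n$. We will prove that
$$\varphi(g_1,g_2)\notin\gamma_{2n+1}\mathcal T(X),$$
which implies both conclusions.

Suppose otherwise, and write $\varphi(g_1,g_2)$ as a product of commutators of length $2n+1$. The isotopy realizing this relation gives a bundle with fiber $X$ over a finite 2–complex. Its 1–cells correspond to the $f_\kappa$ and to the other diffeomorphisms that occur, and its 2–cell corresponds to the relation. All spin$^c$ structures extend over this bundle, since the obstructions lie in $H^3$ of the base. Pull the bundle back to a closed manifold $B$ with the same fundamental group.

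Fix a word $\mathbf a=a_1\cdots a_n$ with $\varphi_{\mathbf a}\neq0$. We use $N=2n+1$ labels, each with a *color* $\kappa\in\{0,\dots,4\}$. One label has color 0, and we set its variable $m$ equal to zero. For each $l\le n$ there are two more labels, of colors $2a_l-1$ and $2a_l$, whose variables we call $s_l$ and $t_l$. To a label of color $\kappa$ we assign $\mathfrak t_\kappa$ and $L_\kappa$. Now choose $r$ large and form the group $\Gamma$.

By Lemma 5.2(a) and Theorem 3.1, each $f_\kappa$ lies in $\Gamma_1^0$, and $\mathrm{sw}_i(f_\kappa)\neq0$ exactly when $i$ has color $\kappa$. The exponent $a_{il}$ in $\Pi$ is 1 for labels of the same color. By Lemma 5.2(b) it is at most $-2$ for labels of different colors.

The element $x=[f_0,\varphi(g_1,g_2)]$ lies in $\gamma_{N+1}\pi_1B$. So Theorem 4.2(a) gives $\nu_I(x)=0$. On the other hand, modulo commutators of length $N+1$, the Jacobi identity gives
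$$x=\sum_{\mathbf b}\varphi_{\mathbf b}\,[f_0,g_{b_1},\dots,g_{b_n}]. \tag{6}$$
We obtain a contradiction by choosing $P$ in (5) so as to isolate the word $\mathbf a$.

For $\epsilon=1,2$, let $n_\epsilon$ be the number of $l$ with $a_l=\epsilon$, and let
$$\Delta_\epsilon=\det\Big(\frac1{s_l-t_{l'}}\Big)_{a_l=a_{l'}=\epsilon}.$$
Define
$$\Theta=\frac1{t_1\cdots t_n}\ \prod_{\epsilon=1}^2\Delta_\epsilon^2\Big(\sum_{a_l=\epsilon}(s_l-t_l)\Big)^{n_\epsilon}\prod_{\substack{l<l'\\ a_l\neq a_{l'}}}\frac{t_{l'}}{t_{l'}-t_l}.$$
This function vanishes when two variables of the same color coincide. Its only poles have order at most two, and occur where variables of different colors coincide. So $P=\Theta/\Pi$ is a polynomial.

Expand each $g_\epsilon$ in (6) by the Jacobi identity, and apply (5). Every enumeration that contributes begins with the label of color 0. It continues with $n$ consecutive pairs, each consisting of an $s$ and a $t$ belonging to the same letter, and the letters of the pairs spell $\mathbf b$.

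Fix such a pairing and the order of the pairs. The two orders within each pair occur with opposite signs. Up to the overall sign $(-1)^n$, summing over them therefore takes the residue of each $s$ at its partner $t$.

Let $z_1,\dots,z_n$ be the differences $s-t$ within the pairs. Then $\Delta_1^2\Delta_2^2=H\prod_pz_p^{-2}$, where $H$ is holomorphic near $z=0$ and equals 1 there. The powers of sums in $\Theta$ form a homogeneous polynomial of degree $n$ in $z$, in which $z_1\cdots z_n$ has coefficient $n_1!\,n_2!$. The remaining factors involve only the $t_l$. So these residues contribute $n_1!\,n_2!$.

What is left is the constant term of
$$\prod_{l<l',\ a_l\neq a_{l'}}\frac1{1-t_l/t_{l'}},$$
expanded in the region given by the order of the pairs. This constant term is 1 if $t_l$ precedes $t_{l'}$ in every factor, and 0 otherwise. The first case does occur, and it forces $\mathbf b=\mathbf a$.

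Consequently $\langle\theta_P,\nu_I(x)\rangle$ is a non-zero integer multiple of $\varphi_{\mathbf a}$ times a product of the non-zero numbers $\mathrm{SW}(f_\kappa,K_\kappa)$. This contradicts $\nu_I(x)=0$. ∎

*Proof of Theorem 1.* Since $M$ has a basic class, $b^+(M)$ is odd. So $b^+(X)\ge4$ is even, and $b^-(X)\ge4$. Since $M$ is indefinite, Wall's theorem [W] realizes every automorphism of the intersection form of $X$ by a diffeomorphism.

Let $\tau$ be the identity on $M$, summed with a diffeomorphism of $S^2\times S^2$ acting by $-1$ on second homology. The reduction of $\mathrm{SW}(\cdot,K)$ modulo 2 is defined and additive on all orientation-preserving diffeomorphisms fixing $K$. For characteristic $K\in H^2(M)$, the gluing formula [BK1, Theorem 1.1] states that
$$\mathrm{SW}(\tau,K)\equiv\mathrm{SW}_M(K)\pmod2.$$

Let $K\neq0$ have odd invariant. Its orbit under the automorphisms of the form of $M$ is infinite, as Eichler transvections show, while $M$ has only finitely many basic classes. So some automorphism carries a non-basic class to $K$. Extend it by the identity on $H^2(S^2\times S^2)$, and realize it by a diffeomorphism $\phi$ of $X$.

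The diffeomorphism $f=\tau\phi\tau^{-1}\phi^{-1}$ acts trivially on homology, and
$$\mathrm{SW}(f,K)\equiv\mathrm{SW}_M(K)+\mathrm{SW}_M(\phi^{-1}K)\equiv1\pmod2.$$
Theorem 5.1 now applies. ∎
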